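\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Degrees and minimal rational curves]{The sharp degree bound for varieties connected by minimal rational curves}
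\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider projective $n$-folds carrying a bracket generating family of standard rational curves of anticanonical degree $d$. We prove that a line bundle of degree one on these curves has volume at most $(n+2-d)!$, and that this value is attained for all $n$ and $d$. This is the optimal form of the inequality of Campana, Nadel and Koll\'ar--Miyaoka--Mori. For a Fano manifold of Picard number one it gives $(-K_X)^n\leq(n+2-d)!\,d^n$, where $d$ is the least degree of a free rational curve. It follows that the $n$-th root of the degree is at most $(e^{-2}+o(1))\,n^2/\log n$, and that the conjectured bound $(n+1)^n$ holds for $n\leq 7$. In the proof we pass to the symbol algebra of the distribution spanned by the curves, and then lower $n$ and $d$ one step at a time.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
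The Segre variety $S_m=(\bbP^1)^m$ has degree $m!$. Through each of its points there pass $m$ lines, and chains of these lines join any two points. Now let $X$ be the cone over $S_m$ with vertex $\bbP^{p-1}$, the vertex being empty if $p=0$. It has dimension $n=m+p$, and its degree is still $m!$. Away from the vertex, $X$ is the total space of $\cO(1,\dots,1)^{\oplus p}$. So a line $\gamma:\bbP^1\to X$ which misses the vertex satisfies
\begin{equation}\label{std}
\gamma^*T_X\simeq\cO(2)\oplus\cO(1)^{d-2}\oplus\cO^{n+1-d},
\end{equation}
with $d=p+2$. In terms of $n$ and $d$ the degree of the cone is $(n+2-d)!$. We will show that no variety connected by curves of this kind does better.

We work over $\bbC$. A map from $\bbP^1$ to the smooth locus of a variety is called \emph{standard of degree $d$} if it satisfies (\ref{std}). Necessarily $2\leq d\leq n+1$.

\begin{definition}
Let $X$ be a normal projective variety. A \emph{connecting family of degree $d$} on $X$ is a set $\cK$ of maps such that:
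\begin{itemize}
\item[i)] $\cK$ is a finite union of components of the open subset of $\Hom(\bbP^1,X_{\rm reg})$ formed by the standard maps of degree $d$,
\item[ii)] the distribution $\cD$, spanned at a general point of $X$ by the tangent vectors to the members of $\cK$, is bracket generating.
\end{itemize}
\end{definition}

The main examples are the Fano manifolds of Picard number one. On such a manifold the free rational curves of least anticanonical degree $d$ give a connecting family. Using chains of these curves, Campana \cite{Cam}, Nadel \cite{Nad} and Koll\'ar, Miyaoka and Mori \cite{KMM} proved that
\begin{equation}\label{old}
(-K_X)^n\leq (nd)^n\leq\big(n(n+1)\big)^n.
\end{equation}
The expected bound is
\begin{equation}\label{conj}
(-K_X)^n\leq(n+1)^n,
\end{equation}
see \cite{Ran,Hw2}. It fails for higher Picard number \cite{Deb}.

The inequality (\ref{old}) comes from an estimate of the multiplicity of a divisor at a general point. The same is true of its refinement by Hwang and Kebekus \cite{HK}, and of the bound $(\max(in,n+1))^n$ of Ran and Clemens \cite{Ran,RC}, where $i$ is the index. Hwang \cite{Hw2} proved (\ref{conj}) for $n=4$, and K.~Fujita \cite{Fuj} proved it for K\"ahler--Einstein manifolds. Recently Lyu and Zhang \cite{LZ} showed that semistability of $T_X$ is enough, and Bie and Yu \cite{BY} gave a version of their estimate in terms of the Harder--Narasimhan slopes of $T_X$. Since $T_X$ is semistable for $n\leq6$ \cite{Hw1}, this gives (\ref{conj}) up to dimension six. In general $T_X$ may be unstable \cite{Kan}.

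Here we determine the best possible form of (\ref{old}). For a line bundle $L$ we write $\vol(L)=\limsup_t n!\,h^0(X,L^t)/t^n$. If $L$ is ample this is its degree.

\begin{theorem}\label{main}
Let $X$ be a normal projective variety of dimension $n$ with a connecting family $\cK$ of degree $d$. Let $L$ be a line bundle, and let $\lambda\geq 1$ be an integer with $\deg\gamma^*L\leq\lambda$ for all $\gamma\in\cK$. Then
$$\vol(L)\leq(n+2-d)!\,\lambda^n.$$
\end{theorem}

The cones above give equality for all $2\leq d\leq n+1$. Equality also holds for quadrics, for $\bbP^2\times\bbP^2$, and for every complete flag variety with $L^2=K_X^{-1}$.

\begin{theorem}\label{fano}
Let $X$ be a Fano manifold of dimension $n$ and Picard number one, and let $d$ be the least anticanonical degree of a free rational curve on $X$. Then
\begin{equation}\label{new}
(-K_X)^n\leq(n+2-d)!\,d^n.
\end{equation}
In particular:
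\begin{itemize}
\item[a)] if $n\leq7$, then (\ref{conj}) holds, with equality only for $\bbP^n$,
\item[b)] if $n\geq3$, then
$$\sqrt[n]{(-K_X)^n}\leq n^{3/n}\,\frac{n^2}{e^2(\log n-1)}.$$
\end{itemize}
\end{theorem}

We do not prove (\ref{conj}) for $n\geq8$. Section \ref{sharp} shows that it cannot follow from the existence of a connecting family alone. There we give singular Fano varieties of Picard number one, with such a family, for which the bound in b) is asymptotically attained.

If $L$ were very ample and $\lambda=1$, one would try to prove Theorem \ref{main} by taking $d-2$ hyperplane sections. In general no suitable sections are available on $X$. We therefore replace $X$ by the nilpotent group of the symbol algebra of $\cD$ \cite{Tan}. On this group we write down a substitute for a hyperplane, and we show that the lines contained in it are still bracket generating (Proposition \ref{cut}). Repeating this we arrive at $d=2$, which is treated by reduction modulo a prime. The study of minimal rational curves through the distribution $\cD$ and its brackets is due to Hwang and Mok \cite{HM}.

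\section{Flat models and affine webs}
Let $\gm=\gm_1\oplus\dots\oplus\gm_\mu$ be a graded nilpotent Lie algebra generated by $\gm_1$. Its simply connected group $M$ is identified with $\gm$ by the exponential map. Elements of $\gm$ act on functions on $M$ as left invariant vector fields.

\begin{definition}
A \emph{flat model of type $(n,k)$} is a pair $(\gm,C)$, where $\dim\gm=n$ and $C\subset\gm_1$ is a closed algebraic cone such that:
\begin{itemize}
\item[i)] $C$ has pure dimension $k\geq1$ and spans $\gm_1$,
\item[ii)] $[c,T_cC]=0$ for all $c$ in a dense open subset of $C$.
\end{itemize}
We put $V_s(\gm,C)=\{F\in\bbC[M]~|~c^{s+1}F=0\text{ for all }c\in C\}$.
\end{definition}

Thus $F\in V_s(\gm,C)$ iff $F$ has degree at most $s$ on every line $\tau\mapsto y\exp(\tau c)$, with $y\in M$ and $c\in C$. The hypersurfaces used in our induction are not groups, so we also need a curved notion.

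\begin{definition}
An \emph{affine web of type $(n,k)$} is a connected complex $n$-manifold $Y$ with finitely many $k$-dimensional abelian Lie algebras $\gb$ of holomorphic vector fields, such that:
\begin{itemize}
\item[i)] each $\gb$ spans a subbundle of rank $k$ in $TY$,
\item[ii)] all these vector fields together are bracket generating at some point.
\end{itemize}
We denote by $V_s(Y)$ the space of holomorphic functions $F$ on $Y$ with $Z^{s+1}F=0$ for every $\gb$ and every $Z\in\gb$.
\end{definition}

The local orbits of each $\gb$ have an affine structure. The space $V_s(Y)$ consists of the functions which are polynomials of degree at most $s$ on all of them.

For a flat model, as well as for an affine web, we define the \emph{volume} by
$$\vol=\limsup_{s\to\infty}\frac{n!\,\dim V_s}{s^n}\in[0,\infty].$$
Spaces like $V_s$ on Lie groups were shown to be finite dimensional by Antonelli and Le Donne \cite{AL}. We do not use this: our estimates apply to each finite dimensional subspace of $V_s$.

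The next class belongs to both settings.

\begin{definition}
A flat model is \emph{monomial} if $\gm_1$ has a basis $e_1,\dots,e_r$ such that:
\begin{itemize}
\item[i)] $\gm$ is $\bbZ^r$-graded, the degree of $e_j$ being the $j$-th unit vector,
\item[ii)] $C$ is a union of subspaces $\gb_B=\Span(e_j,~j\in B)$, for certain $k$-element sets $B\subset\{1,\dots,r\}$, called \emph{blocks}.
\end{itemize}
\end{definition}

In a monomial model the blocks cover $\{1,\dots,r\}$ and each $\gb_B$ is abelian. So the algebras $\gb_B$ form an affine web on $M$.

\section{Reduction to a monomial model}
\subsection{Passage to the symbol}
Let $\cD$ be a bracket generating holomorphic distribution. Let $x$ be a point near which all terms of the flag $\cD\subset\cD+[\cD,\cD]\subset\dots$ have constant rank, and let $\gm$ be the symbol algebra at $x$, so that $\gm_1=\cD_x$. We denote by $\delta_\eps$ the dilation acting on $\gm_j$ as $\eps^j$.

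We use the nilpotent approximation theorem \cite[Section 5]{Bel}, whose proof is the same in the holomorphic case. It gives a chart with values in $\gm$, sending $x$ to $0$, such that for every local section $Z$ of $\cD$
\begin{equation}\label{nil}
\eps\,\delta_\eps^*Z\longrightarrow Z(x)\quad\text{as }\eps\to0,
\end{equation}
uniformly on compact sets. Here $Z(x)\in\gm_1$ is viewed as a left invariant field on $M$.

For a germ $F\neq 0$ at $x$, let ${\rm in}(F)\in\bbC[M]$ be the part of its Taylor series of lowest weight for $\delta_\eps$. If $V$ is a finite dimensional space of germs, the span ${\rm in}(V)$ of these polynomials has the same dimension as $V$.

\begin{proposition}\label{symb}
Suppose that for $y$ near $x$ we are given holomorphic discs $\gamma_y$ tangent to $\cD$ and depending holomorphically on $y$, with $\gamma_y(0)=y$ and $\gamma_x'(0)=c$. Suppose that for $F\in V$ each function $F\circ\gamma_y$ either vanishes identically or has at most $s$ zeros, counted with multiplicity. Then $c^{s+1}$ annihilates ${\rm in}(V)$.
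\end{proposition}
\begin{proof}
If $G={\rm in}(F)$ has weight $w$, then $\eps^{-w}F\circ\delta_\eps\to G$ uniformly on compact sets. Fix $g\in M$ and consider the curves
$$\sigma_\eps(\tau)=\delta_\eps^{-1}\big(\gamma_{\delta_\eps g}(\eps\tau)\big).$$
Write $\gamma_y'(\tau)=\sum u_j(y,\tau)Z_j$ in a frame $(Z_j)$ of $\cD$. Then $\sigma_\eps(0)=g$ and
$$\sigma_\eps'(\tau)=\sum u_j(\delta_\eps g,\eps\tau)\,(\eps\delta_\eps^*Z_j)(\sigma_\eps(\tau)).$$
By (\ref{nil}) we get $\sigma_\eps(\tau)\to g\exp(\tau c)$, uniformly on compact subsets of $\bbC$. By Hurwitz's theorem, the polynomial $G(g\exp(\tau c))$ is zero or has at most $s$ zeros. So its degree is at most $s$.
\end{proof}

\begin{corollary}\label{web}
For every affine web $Y$ there is a flat model of the same type with $\vol(Y)\leq\vol(\gm,C)$.
\end{corollary}
\begin{proof}
Let $\cD$ be spanned by the fields of the web, and let $x$ be a general point. Take for $C$ the union of the spaces $\gb(x)\subset\gm_1$. They are abelian in $\gm$, because the fields in $\gb$ commute. Now apply Proposition \ref{symb} to the flow lines of each $Z\in\gb$.
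\end{proof}

\subsection{The symbol of a connecting family}
The commutation relation in the next proof is an observation of Hwang and Mok \cite{HM}.

\begin{proposition}\label{curves}
Under the assumptions of Theorem \ref{main} there is a flat model of type $(n,d-1)$ with $\vol(L)\leq\lambda^n\vol(\gm,C)$.
\end{proposition}
\begin{proof}
Let $x\in X$ be general and let $\gm$ be the symbol of $\cD$ at $x$. Let $C$ be the closure of the set of vectors $\gamma'(0)$, where $\gamma\in\cK$ and $\gamma(0)=x$. It is a cone spanning $\gm_1$.

For $\gamma\in\cK$ let $T^+=\cO(2)\oplus\cO(1)^{d-2}\subset\gamma^*T_X$. Since $H^1(\gamma^*T_X(-1))=0$, the deformations of $\gamma$ which fix the image of one point are unobstructed. The sections of $\gamma^*T_X$ vanishing at $0$ lie in $T^+$, and their derivatives at $0$ fill the fibre $T^+_0$. So, on the maps with $\gamma(0)=x$, the differential of $\gamma\mapsto\gamma'(0)$ has image $T^+_0$. It follows that $C$ has pure dimension $d-1$, and that $T_cC=T^+_0$ at a general $c=\gamma'(0)$. The same argument shows that, near $x$, the bundle $T^+$ of any member of $\cK$ is contained in $\cD$.

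Let $w\in T^+_0$. Choose a section of $T^+$ which equals $w$ at $0$ and vanishes at $\infty$. Integrate it to a deformation $\gamma_\eta$ with $\gamma_\eta(\infty)$ fixed. For each $\eta$ the section $\partial_\eta\gamma_\eta$ vanishes at $\infty$, so it lies in the bundle $T^+$ of $\gamma_\eta$. Hence the map $(\tau,\eta)\mapsto\gamma_\eta(\tau)$ is tangent to $\cD$ near $(0,0)$. Every 1-form $\theta$ annihilating $\cD$ pulls back to zero, and so $\der\theta(c,w)=0$. This says that $[c,w]=0$ in $\gm$. Thus $(\gm,C)$ is a flat model.

The map $\cK\to X$, $\gamma\mapsto\gamma(0)$, is a submersion, and its local sections give families $\gamma_y$ as in Proposition \ref{symb}. A section of $L^t$ vanishes on $\gamma_y$ or has at most $t\lambda$ zeros there. Trivializing $L$ near $x$, we obtain $h^0(X,L^t)\leq\dim V_{t\lambda}(\gm,C)$.
\end{proof}

\subsection{Degeneration of the cone}
We now degenerate the cone and the Lie algebra together. The weights are chosen so that the limit algebra is still generated in degree one.

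\begin{proposition}\label{mono}
For every flat model $(\gm,C)$ there is a monomial model $(\gm^0,C^0)$ of the same type with $\vol(\gm,C)\leq\vol(\gm^0,C^0)$.
\end{proposition}
\begin{proof}
Choose a basis $e_1,\dots,e_r$ of $\gm_1$ consisting of elements of $C$, and give $e_j$ a positive integer weight $w_j$. If $(w_1,\dots,w_r)$ avoids finitely many hyperplanes, then:
\begin{itemize}
\item[1)] distinct multi-indices $\alpha\in\bbZ_{\geq0}^r$ with $|\alpha|\leq\mu$ have distinct weights $\sum w_j\alpha_j$,
\item[2)] the initial ideals of $C$ for the weights $\pm w$ are monomial \cite[Chapter 1]{Stu}.
\end{itemize}
Each iterated bracket of the $e_j$ has a multi-index, and hence a weight. Choose a basis $(b_i)$ of $\gm$ among these brackets so that, for every $\nu$, the $b_i$ of weight $\leq\nu$ span all brackets of weight $\leq\nu$. This basis contains the $e_j$. Put
$$T_\eps b_i=\eps^{w(b_i)}b_i,\qquad[u,v]_\eps=T_\eps^{-1}[T_\eps u,T_\eps v],\qquad C^\eps=T_\eps^{-1}C.$$

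The bracket $[b_i,b_j]$ involves only basis vectors of weight at most $w(b_i)+w(b_j)$. So $[\ ,\ ]_\eps$ has a limit as $\eps\to0$. The limit algebra $\gm^0$ is the graded algebra of the weight filtration of $\gm$. It is generated by the $e_j$, and it is $\bbZ^r$-graded by 1).

Let $\mathcal C\subset\gm_1\times\bbC$ be the closure of the union of the sets $C^\eps\times\{\eps\}$, $\eps\neq0$, and let $C^0$ be its fibre over $0$. Then $C^0$ has pure dimension $k$. It contains all the $e_j$, and by 2) it is a union of coordinate subspaces $\gb_B$.

We check that $\gb_B$ is abelian in $\gm^0$. Near a general point of $\gb_B\times\{0\}$, the coordinate projection $\mathcal C\to\gb_B\times\bbC$ is finite and is branched only over $\eps=0$. Thus a branch of $\mathcal C$ has a holomorphic parametrization $(\phi(b,\eta),\eta^a)$, with $b$ in an open subset of $\gb_B$ and $\phi(b,0)=b$. For $v\in\gb_B$ and $\eta\neq0$ we have $[\phi,\partial_v\phi]_{\eta^a}=0$, because $(\gm,C)$ is a flat model. Letting $\eta\to0$ we get $[b,v]_0=0$. So $(\gm^0,C^0)$ is a monomial model.

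Finally, let $V\subset V_s(\gm,C)$ be finite dimensional. The spaces $\{F\circ T_\eps~|~F\in V\}$ have a limit $V^0$ in a Grassmannian of polynomials of bounded degree. In exponential coordinates the operator $c^{s+1}$ depends polynomially on $c$ and on the bracket. Since each point of $C^0$ is a limit of points of the cones $C^\eps$, we have $V^0\subset V_s(\gm^0,C^0)$.
\end{proof}

\section{The volume of a monomial model}
In this section $(\gm,C)$ is a monomial model of type $(n,k)$.

\subsection{Case $k=1$. Reduction modulo a prime}
Now the blocks are single indices, and $V_s$ is given by the equations $e_j^{s+1}F=0$. Suppose for a moment that $\gm$ is the nilradical of a Borel subalgebra of a simple Lie algebra. Then $V_s$ is the irreducible module of highest weight $s\rho$. When $s+1$ is prime it reduces to the Steinberg module, which is free of rank one over the Frobenius kernel of $M$ \cite{Jan}. The next proof carries one half of this fact over to any $\gm$. Frobenius neighbourhoods were used to measure positivity of line bundles in \cite{MS}.

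\begin{proposition}\label{base}
If $k=1$, then $\vol(\gm,C)\leq n!$.
\end{proposition}
\begin{proof}
Since the $e_j$ generate $\gm$, some map
$$\Psi(\tau_1,\dots,\tau_a)=\exp(\tau_1e_{j_1})\cdots\exp(\tau_ae_{j_a})$$
has a nonzero Jacobian minor of size $n$. Let $R\subset\bbC$ be a finitely generated ring over which the group law is defined, and in which one coefficient of this minor is a unit. For every large prime $P$ the ring $R$ has a maximal ideal containing $P$. Choose a valuation ring $R'$ of $\bbC$ dominating this ideal. Its residue field $\bbF$ is algebraically closed of characteristic $P$, and $\Psi$ is dominant over $\bbF$.

We claim that $\dim V_s\leq P^n$ whenever $s<P$. A finite dimensional subspace of $V_s$ has a basis with coefficients in $R'$ whose reduction is linearly independent over $\bbF$. To find it, normalize a maximal minor of least valuation to be the identity matrix. If $F$ is in the span of the reduced basis, then $F(y\exp(\tau e_j))$ has degree at most $s$ in $\tau$.

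For $y\in M(\bbF)$ let $N_y$ be the subscheme defined by the $P$-th powers of the functions vanishing at $y$. It has length $P^n$. Suppose that $F$ vanishes on $N_y$. Let $A$ be the coordinate ring of $N_y$, and let $z\in M(A)$ be the tautological point. The coordinates of $z\exp(\tau e_j)$ differ from those of $z$ by multiples of $\tau$. Hence $z\exp(\tau e_j)$ is a point of $N_y$ with values in $A[\tau]/(\tau^P)$. So the polynomial
$$F(z\exp(\tau e_j))\in A[\tau]$$
is divisible by $\tau^P$. Its degree is less than $P$, and therefore it is zero. This means that, for every $\tau\in\bbF$, the function $F$ vanishes on $N_y\exp(\tau e_j)=N_{y\exp(\tau e_j)}$.

By repeating this step we see that, if $F$ vanishes on $N_1$, then it vanishes on the image of $\Psi$, and so $F=0$. Restriction to $N_1$ is thus injective, which proves the claim. By the prime number theorem we may choose $P>s$ with $P/s\to1$.
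\end{proof}

\subsection{Case $k\geq2$. A hypersurface with bracket generating lines}
For a function $f$ on $M$ we write $f_j=e_jf$. If $f\in V_1$, then $f$ is affine on the orbits of each $\gb_B$, and the functions $f_j$ with $j\in B$ are constant on these orbits. On the set where no $f_j$ vanishes we put
\begin{equation}\label{Z}
Z_{jl}=\frac{1}{f_j}\,e_j-\frac{1}{f_l}\,e_l,\qquad j,l\text{ in a common block}.
\end{equation}
These fields are tangent to the level sets of $f$. Those coming from one block span an abelian Lie algebra of dimension $k-1$. Its orbits are hyperplanes in the orbits of $\gb_B$.

We need an $f$ for which the fields (\ref{Z}) are bracket generating on a level set. A linear function is not always enough, as one sees for $\gm=\bbC^4$ with the blocks $\{1,2\}$ and $\{3,4\}$.

\begin{proposition}\label{cut}
If $k\geq2$, there are $f\in V_1$ and a connected open piece $Y$ of a level set of $f$ on which the fields (\ref{Z}) define an affine web of type $(n-1,k-1)$.
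\end{proposition}
\begin{proof}
\emph{Construction of $f$.} Join two indices if they lie in a common block. Fix a block $B_0$. Let $I$ be the connected component containing $B_0$, and let $J$ be its complement, which may be empty. Every block lies in $I$ or in $J$.

Grade $\gm$ by the total degree in the generators $e_j$, $j\in J$. Then $\gm=\mathfrak a\rtimes\mathfrak h$, where $\mathfrak h$ is the part of degree zero and $\mathfrak a$ is the part of positive degree. Accordingly we write $y\in M$ as $y=ah$. Let $\xi$ be a linear form on $\mathfrak a$ vanishing in degrees $\geq2$, and put $g(y)=\xi(\log a)$. Since $\xi\circ\log$ is a homomorphism on $\exp\mathfrak a$, we have
$$e_jg=0\quad(j\in I),\qquad\qquad e_jg=\xi(\Ad_he_j)\quad(j\in J).$$

For $j\in J$ let $\nu_j\geq0$ be the largest $\nu$ such that $(\ad c)^\nu e_j\neq0$ for some $c\in\gb_{B_0}$. Fix $i\in B_0$. Choose $c=\sum c_le_l\in\gb_{B_0}$ which realizes all the $\nu_j$, with $c_l\neq0$ for all $l\in B_0$, and with $c_i=1$. The vectors $(\ad c)^\nu e_j$, where $j\in J$ and $0\leq\nu\leq\nu_j$, are linearly independent by the $\bbZ^r$-grading. So we can choose $\xi$ with
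$$\xi\big(\exp(\tau\ad c)\,e_j\big)=\tau^{\nu_j},\qquad j\in J.$$
For $j\in J$ put $\beta_j=-j^{\nu_j+1}$. For $j\in I$ choose numbers $\beta_j\neq0$ with $\sum_{l\in B_0}\beta_lc_l=0$, which is possible since $k\geq2$. Let $x_j:M\to\bbC$ be the homomorphisms with $e_lx_j=\delta_{jl}$, and define
$$f=\sum_{j=1}^r\beta_jx_j+x_i\,g.$$
Then
\begin{equation}\label{fj}
f_j=\beta_j+\delta_{ij}\,g\quad(j\in I),\qquad\qquad f_j=\beta_j+x_i\,\xi(\Ad_he_j)\quad(j\in J).
\end{equation}
The function $g$ is constant along $e_l$ for $l\in I$, while $x_i$ and $h$ are constant along $e_l$ for $l\in J$. Hence $e_lf_j=0$ whenever $j,l$ are in a common block, and $f\in V_1$.

At the identity we have $f_j=\beta_j\neq0$ and $\der f(c)=0$. So for $y$ near the identity we can choose $c(y)\in\gb_{B_0}$, depending holomorphically on $y$, with $c(1)=c$ and $\der f_y(c(y))=0$. For $j\in J$ consider
$$P_j(\tau)=f_j\big(y\exp(\tau c(y))\big).$$
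By (\ref{fj}) this is a polynomial of degree at most $\nu_j+1$. For $y=1$ it equals $\tau^{\nu_j+1}-j^{\nu_j+1}$, whose roots have modulus $j$. Therefore, for all $y$ near the identity,
\begin{equation}\label{cop}
\deg P_j=\nu_j+1,\quad\text{and the }P_j,\ j\in J,\text{ are pairwise coprime}.
\end{equation}

\emph{First integrals.} Take a small open set $U$ near the identity on which no $f_j$ vanishes, (\ref{cop}) holds, and the Lie algebra generated by the fields (\ref{Z}) spans a distribution of constant rank. We may assume that $U$ is a Frobenius chart for this distribution. Let $\cA$ be the ring of its first integrals on $U$. It contains $f$, and we have to show that $\der u\wedge\der f=0$ for every $u\in\cA$.

For $u\in\cA$ put $\kappa_j=(e_ju)/f_j$. The equations $Z_{jl}u=0$ say that $\kappa_j=\kappa_l$ if $j$ and $l$ are in a common block. In particular the $\kappa_j$ with $j\in I$ are all equal to one function $\kappa$.

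For a block $B$ let $\pi_B:M\to M/\exp\gb_B$ be the projection. The map $(f,\pi_B)$ is a submersion on $U$, and the tangent spaces to its fibres are spanned by the $Z_{jl}$ with $j,l\in B$. So locally
\begin{equation}\label{Phi}
u=\Phi(f,\pi_B),\qquad\kappa_j=\frac{\partial\Phi}{\partial f}(f,\pi_B)\quad\text{for }j\in B.
\end{equation}

We now show that $\kappa_j=\kappa$ for $j\in J$ as well. Put $\omega=\der u-\kappa\,\der f$ and fix $y\in U$. Along the line $y\exp(\tau c(y))$ both $f$ and $\pi_{B_0}$ are constant. By (\ref{Phi}), for small $\tau$ the form $\omega$ along this line is the pullback by $\pi_{B_0}$ of a single covector. Moreover
$$\pi_{B_0}\big(y\exp(\tau c(y))\exp(\eps e_j)\big)=\pi_{B_0}\Big(y\exp\big(\eps\exp(\tau\ad c(y))\,e_j\big)\Big).$$
Hence the value of $\omega(e_j)$ along the line is
$$Q_j(\tau)=\omega_y\big(\exp(\tau\ad c(y))\,e_j\big),$$
a polynomial of degree at most $\nu_j$. On the other hand $\omega(e_j)=(\kappa_j-\kappa)f_j$. Take $l\neq j$ in a block containing $j$. Since $\kappa_j=\kappa_l$, we get
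$$Q_jP_l=Q_lP_j.$$
By (\ref{cop}) the polynomial $P_j$ divides $Q_j$ and has larger degree. So $Q_j=0$, and setting $\tau=0$ gives $\kappa_j(y)=\kappa(y)$.

Write $\partial u=\kappa$. We have shown that
$$e_ju=f_j\,\partial u\qquad\text{for all }j\text{ and all }u\in\cA.$$
By (\ref{Phi}), applied to every block, $\partial u$ is again in $\cA$. Consider the vector fields $Z$ on $U$ such that $Zu=(Zf)\,\partial u$ for all $u\in\cA$. For two such fields we have
$$ZZ'u=(ZZ'f)\,\partial u+(Zf)(Z'f)\,\partial^2u,$$
so these fields form a Lie algebra. It contains the $e_j$, and hence all of $\gm$. Thus $\der u=\partial u\,\der f$.

The fields (\ref{Z}) are therefore bracket generating on the level sets of $f$ in $U$. We take for $Y$ a connected component of one of them.
\end{proof}

\begin{proposition}\label{step}
For $Y$ as in Proposition \ref{cut} we have $\vol(\gm,C)\leq\vol(Y)$.
\end{proposition}
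\begin{proof}
Subtracting a constant, we may assume that $f=0$ on $Y$. Let $W_a\subset V_s(\gm,C)$ consist of the functions vanishing to order at least $a$ along $Y$. The linear map $F\mapsto(F/f^a)|_Y$ on $W_a$ has kernel $W_{a+1}$.

On an orbit of $\gb_B$ through a point of $Y$, the function $f$ is affine and not constant, and $F\in W_a$ is a polynomial of degree at most $s$ divisible by $f^a$. So $F/f^a$ has degree at most $s-a$ there. Hence $W_a/W_{a+1}$ embeds in $V_{s-a}(Y)$ for $a\leq s$. Since these orbits fill an open set, we also get $W_{s+1}=0$. Thus
$$\dim V_s(\gm,C)\leq\sum_{t=0}^s\dim V_t(Y).$$
As $\sum_{t\leq s}t^{n-1}/(n-1)!\sim s^n/n!$, the assertion follows.
\end{proof}

\subsection{The induction}
The reductions can now be put together.

\begin{theorem}\label{model}
Every flat model and every affine web of type $(n,k)$ has volume at most $(n+1-k)!$.
\end{theorem}
\begin{proof}
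We use induction on $k$. By Corollary \ref{web} and Proposition \ref{mono} it is enough to treat monomial models. For $k=1$ this is Proposition \ref{base}. For $k\geq2$, Propositions \ref{cut} and \ref{step} bound the volume by that of an affine web of type $(n-1,k-1)$, and $(n-1)+1-(k-1)=n+1-k$.
\end{proof}

Taking $k=d-1$ and using Proposition \ref{curves}, we obtain Theorem \ref{main}.

\section{Fano varieties of Picard number one}
\subsection{The smooth case}
We apply Theorem \ref{main} to the anticanonical bundle.

\begin{proof}[Proof of Theorem \ref{fano}]
A general deformation of a free rational curve of least degree is standard \cite[IV.2.9]{Kol}. Let $\cK$ be a component of the space of standard maps of degree $d$. We recall why $\cD$ is bracket generating.

If it is not, its brackets generate a saturated foliation $\mathcal F\subset T_X$ of some corank $q>0$. A general $\gamma\in\cK$ avoids the singular set of $\mathcal F$, which has codimension at least two \cite[II.3.7]{Kol}. So $\gamma$ lies in a leaf, and the Bott connection shows that $\gamma^*(T_X/\mathcal F)$ has degree zero. Since ${\rm Pic}(X)\simeq\bbZ$, the line bundle $\det(T_X/\mathcal F)$ is trivial. Then $\mathcal F$ is defined by a nonzero holomorphic $q$-form. This is impossible, because $h^{q,0}(X)=h^{0,q}(X)=0$ by Kodaira vanishing.

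Thus $\cK$ is a connecting family, and Theorem \ref{main} with $L=K_X^{-1}$ and $\lambda=d$ gives (\ref{new}).

a) If $d=n+1$, then $X\simeq\bbP^n$ by the theorem of Cho, Miyaoka and Shepherd-Barron \cite{CMS}. For $2\leq d\leq n\leq7$ the right hand side of (\ref{new}) takes the following values.
\begin{center}\small
\begin{tabular}{crrrrrrr}
\toprule
$n$&$d=2$&$d=3$&$d=4$&$d=5$&$d=6$&$d=7$&$(n+1)^n$\\
\midrule
2&8&&&&&&9\\
3&48&54&&&&&64\\
4&384&486&512&&&&625\\
5&3840&5832&6144&6250&&&7776\\
6&46080&87480&98304&93750&93312&&117649\\
7&645120&1574640&1966080&1875000&1679616&1647086&2097152\\
\bottomrule
\end{tabular}
\end{center}
Each of them is smaller than $(n+1)^n$.

b) Put $m=n+2-d\leq n$ and $\ell=\log n-1>0$. Then $m!\leq em(m/e)^m\leq en(n/e)^m$. So the $n$-th root of the right hand side of (\ref{new}) is at most
$$(en)^{1/n}\,(n/e)^{1+2/n}\,d\,e^{-d\ell/n}.$$
It remains to note that $d\,e^{-d\ell/n}\leq n/(e\ell)$ and $en(n/e)^2\leq n^3$.
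\end{proof}

When the index is large, the number $d$ is known, and (\ref{new}) takes a simple form.

\begin{corollary}
Let $X$ be a Fano $n$-fold with ${\rm Pic}(X)=\bbZ H$ and $-K_X=iH$, where $i>\frac{n+1}{2}$. Then $H^n\leq(n+2-i)!$.
\end{corollary}
\begin{proof}
The number $d\leq n+1$ is a positive multiple of $i$, so $d=i$.
\end{proof}

\subsection{Singular examples of nearly maximal degree}\label{sharp}
Theorem \ref{main} uses the smoothness of $X$ only along the curves of $\cK$. So (\ref{new}) and Theorem \ref{fano}\,b) hold for every normal Fano variety with a connecting family: one takes for $L$ a Cartier multiple of $-K_X$. In this generality the assumption of Picard number one gains almost nothing.

\begin{proposition}
Let $m$ be an odd prime, $d\geq2$ and $n=m+d-2$. There is a normal Fano variety $X'$ of dimension $n$, with class group of rank one and with an irreducible connecting family of degree $d$, such that
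$$(-K_{X'})^n=(n+1-d)!\,d^n.$$
\end{proposition}
\begin{proof}
Let $X$ be the cone over $S_m$ from the Introduction, with $p=d-2$, and let $H$ be its hyperplane class. Then ${\rm Cl}(X)\simeq\bbZ^m$ and $-K_X=dH$. Let $\bbZ/m$ permute the factors of $S_m$ cyclically and act trivially on the coordinates of the vertex. Put $X'=X/(\bbZ/m)$.

Outside the vertex, the fixed points lie over the diagonal of $S_m$, which has codimension $m-1\geq2$. So $X\to X'$ is \'etale in codimension one, $-K_{X'}$ is ample, and $(-K_{X'})^n=d^n\,m!/m$. The invariant part of ${\rm Cl}(X)$ has rank one, and hence so has ${\rm Cl}(X')$.

A general line in each of the $m$ families on $X$ misses the vertex and the fixed points. Its image is therefore a standard curve of degree $d$ in the smooth locus of $X'$. The group permutes the $m$ families transitively, so their images form one irreducible family. Its tangent vectors span $T_{X'}$ at a general point.
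\end{proof}

Let $m\to\infty$ through the primes, with $d=\lfloor m/\log m\rfloor$. Stirling's formula then gives
$$\sqrt[n]{(-K_{X'})^n}=\big(e^{-2}+o(1)\big)\,\frac{n^2}{\log n}.$$
Thus both the order and the constant in Theorem \ref{fano}\,b) are optimal for Fano varieties of Picard number one with a connecting family.

\end{document}
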